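\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{ques}[thrm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\KL}{KL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\title{Symmetric hulls of convex bodies and\\ the asymptotic F\'ary--R\'edei conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
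We prove that a convex body $K\subset\R^n$ with centroid at the origin satisfies
$\vol(\conv(K\cup -K))\le(1+o(1))\binom{n}{\lfloor n/2\rfloor}\vol(K)$ as $n\to\infty$, uniformly in $K$. The binomial coefficient is the value for a simplex. Thus the conjecture of F\'ary and R\'edei on the smallest centrally symmetric convex body containing $K$ holds asymptotically, with the sharp constant. The proof rests on a central limit theorem for the one-dimensional fibers of a log-concave density attached to $K$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Several classical inequalities express the principle that the simplex is the least symmetric convex body. For instance, Rogers and Shephard \cite{RS57} showed that, among bodies of given volume, simplices maximize the volume of $K-K$. Godbersen's conjecture makes the same assertion for each mixed volume of $K$ and $-K$, and was recently proved in \cite{KM}.

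This paper concerns the corresponding problem for convex hulls. In 1950, F\'ary and R\'edei \cite{FR} computed the smallest centrally symmetric convex body containing a simplex. It is centered at the centroid, and its volume is $\binom{n}{\lfloor n/2\rfloor}$ times that of the simplex. They conjectured that every convex body $K\subset\R^n$ satisfies
\begin{equation}\label{eq FR}
\min_{x}\ \vol\big(\conv(K\cup(2x-K))\big)\le\binom{n}{\lfloor n/2\rfloor}\vol(K).
\end{equation}
The planar case is classical. We refer to \cite{AEFO} for the history and for the relation with Godbersen's conjecture, and to \cite{FK} for a higher-order version. In general dimension, the best published estimate that we know is the inequality $\vol(\conv(K\cup-K))\le 2^n\vol(K)$ of \cite{RS58}, valid whenever $0\in K$. It exceeds \eqref{eq FR} by a factor of about $\sqrt{\pi n/2}$. It is also an equality for a simplex with a vertex at the origin, so any improvement must use the position of the center.

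We show that \eqref{eq FR} holds up to a factor tending to one, and that the centroid can always be used as the center.

\begin{thrm}\label{thrm main}
There is a sequence $\varepsilon_n\to0$ such that every convex body $K\subset\R^n$ with centroid at the origin satisfies
\begin{equation*}
\vol\big(\conv(K\cup-K)\big)\le(1+\varepsilon_n)\binom{n}{\lfloor n/2\rfloor}\vol(K).
\end{equation*}
\end{thrm}

Together with the computation for the simplex, this determines the asymptotics of the extremal problem.

\begin{cor}
As $n\to\infty$,
\begin{equation*}
\sup_{K\subset\R^n}\ \min_x\ \frac{\vol(\conv(K\cup(2x-K)))}{\vol(K)}=(1+o(1))\sqrt{\frac{2}{\pi n}}\;2^n .
\end{equation*}
\end{cor}

The proof goes as follows. We take independent points $a,b$ from the exponential measure on the cone over $K$, and write $a-b=(z,\tau)\in\R^n\times\R$. The argument of Rogers and Shephard bounds the density of $a-b$ from below by an explicit function $r$, and the theorem becomes the inequality
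\[
\int\max_\tau r(z,\tau)\,dz\le \frac1{\sqrt{2\pi}}+o(1).
\]
On the fibers where $r$ carries a definite share of the mass, we show that the conditional law of $\tau$ is nearly Gaussian with variance one. The remaining fibers may still contribute through narrow peaks of $r$, and a monotonicity argument bounds their contribution with the same constant.

\begin{center}
\begin{tabular}{c|c|c}
 & Tool & Conclusion\\ \hline
Section \ref{sec flow} & the flow $(e^{t}a,e^{-t}b)$ & a bound for the variation of $r$\\ \hline
Section \ref{sec gauss} & linearity of a norm on faces & fibers are Gaussian after adding noise\\ \hline
Section \ref{sec noise} & transport and sample compression & the noise does not change the fibers\\ \hline
Section \ref{sec proof} & Stein's equation & Theorem \ref{thrm main}
\end{tabular}
\end{center}

We do not prove the exact inequality \eqref{eq FR}, and we give no rate for $\varepsilon_n$. Our result does make the following strengthening of \eqref{eq FR} plausible.

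\begin{ques}
Does Theorem \ref{thrm main} hold with $\varepsilon_n=0$?
\end{ques}

\section{Preliminaries}\label{sec prelim}

We put $N=n+1$ and assume that $n$ is large. By approximation and linear invariance, we may assume that $K$ is a polytope and is isotropic, that is, a uniform point of $K$ has mean $0$ and covariance $I$. Then $K$ contains the unit ball and is contained in the ball of radius $N$. We write $H=\conv(K\cup-K)$, and $\|\cdot\|_K$, $\|\cdot\|_H$ for the gauges.

The letters $c,C$ denote positive absolute constants, and $o(1)$ refers to $n\to\infty$, uniformly in $K$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. The letter $G$ denotes a standard Gaussian vector in $\R^n$, independent of the other variables.

\subsection{Log-concave measures}

Log-concavity is preserved by marginals, convolutions and conditioning on affine subspaces. We use the following standard estimates in dimensions one and two; see \cite{BGVV} for background. If $\Xi$ is a real log-concave random variable and $A$ is any event, then
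\begin{equation}\label{eq smallball}
\E\,\Xi^2\le C(\E|\Xi|)^2,\qquad \E[\one_A|\Xi|]\ge c\,\PP(A)^2\,\E|\Xi| .
\end{equation}
The second estimate follows from the small ball inequality $\PP(|\Xi|< t\,\E|\Xi|)\le Ct$. If $(\tau,\Xi)$ is log-concave in $\R^2$ and $\tau$ has density $p$, then
\begin{equation}\label{eq slice}
\int p\log\frac{\sup p}{p}\le1,\qquad p(t)\,\E\big[|\Xi|\bigm|\tau=t\big]\le C\,(\sup p)\,\E|\Xi|\quad\text{for all }t.
\end{equation}
The second estimate holds because an isotropic log-concave density in dimension at most two is bounded by $Ce^{-c|x|}$.

We need two deeper results. The first is due to Klartag \cite{Kla}. The second is a weak form of the $M$-estimate of Bizeul and Klartag \cite{BK}, who obtain a polylogarithmic bound.

\begin{thrm}\label{thrm cited}
Let $K\subset\R^n$ be an isotropic convex body.
\begin{enumerate}
\item The uniform measure on $K$ satisfies $\operatorname{Var}(f)\le C\log n\cdot\E|\nabla f|^2$ for all smooth $f$.
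\item $\E\|G\|_K\le Cn^{1/2-1/25}$.
\end{enumerate}
\end{thrm}

The next lemma will be our means of comparing nearby fibers.

\begin{lem}\label{lem planar}
Let $g$ be a positive log-concave $C^1$ function on $\R^2$, with $g(0,\cdot)$ integrable. Assume that $g(\pm1,t_0)\ge e^{-L}\sup g(0,\cdot)$ for some $t_0$. Then
\[
\int|\partial_1 g(0,t)|\,dt\le(L+1)\int g(0,t)\,dt .
\]
\end{lem}

\begin{proof}
The tangent plane of $\log g$ at $(0,t)$ lies above $\log g$ at both points $(\pm1,t_0)$. Hence $|\partial_1g|\le Lg+(t_0-t)\partial_2g$ at $(0,t)$. Now integrate by parts in $t$.
\end{proof}

\subsection{The cone over $K$}

We identify $\R^n$ with $\R^n\times\{0\}\subset\R^N$, and write $x_N$ for the last coordinate of $x\in\R^N$. Functions on $\R^n$ are also viewed as functions on $\R^N$ that do not depend on $x_N$. Let $\cC$ be the cone over $\widehat K=K\times\{\sqrt N\}$, and let $V$ be $N$ times the norm with unit ball $\conv(\widehat K\cup-\widehat K)$. Then
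\[
V(x)=\sqrt N\,x_N\quad(x\in\cC),\qquad \min_\tau V(z,\tau)=N\|z\|_H .
\]
Let $\mu$ be the probability density $Z^{-1}e^{-V}\one_\cC$, where $Z=n!\,N^{1/2-N}\vol(K)$. It is the law of $(\alpha U,\sqrt N\alpha)$, where $U$ is uniform in $K$ and $N\alpha$ is an independent Gamma variable of shape $N$. Thus if $X$ has law $\mu$, the vector $\xi=X/\sqrt N$ satisfies
\begin{equation}\label{eq xi}
\E\,\xi=(0,1),\qquad I/N\le\Cov(\xi)\le 2I/N .
\end{equation}
This is where the position of the centroid enters.

Let $a,b$ be independent with law $\mu$, and put
\[
v=(z,\tau)=a-b,\qquad u=(a+b)/\sqrt N .
\]
Note that $\E\tau^2=2$ and $\E|u_N-2|=o(1)$. Let $f(v,u)$ be the joint density of $(v,u)$, and let $q$ be the density of $v$. Define
\[
r=2^{-N}Z^{-1}e^{-V},\qquad r^*(z)=\max_\tau r(z,\tau)=2^{-N}Z^{-1}e^{-N\|z\|_H}.
\]
Then $\int r^*=2^{-N}\sqrt N\vol(H)/\vol(K)$. By Stirling's formula, Theorem \ref{thrm main} is equivalent to
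\begin{equation}\label{eq goal}
\int_{\R^n}r^*\le\gamma+o(1),\qquad\text{where }\gamma=1/\sqrt{2\pi}.
\end{equation}

Call a decomposition $v=v_+-v_-$ with $v_\pm\in\cC$ \emph{minimal} if $V(v)=V(v_+)+V(v_-)$, and in this case set $\rho=(v_++v_-)/\sqrt N$. The pairs $(v_++X/2,\,v_-+X/2)$ with $X\in\cC$ lie in $\cC\times\cC$ and have difference $v$; this is the observation underlying \cite{RS57}. They have $u=\rho+\xi$, and
$2^{-N}\mu(v_++X/2)\,\mu(v_-+X/2)=r(v)\mu(X)$. Consequently, for every $v$ and every minimal decomposition of it,
\begin{equation}\label{eq dom}
f(v,u)\,du\ \ge\ r(v)\cdot\Law(\rho+\xi).
\end{equation}
In particular $r\le q$. If $\ell$ is a linear functional with $\ell\le V$, then
\begin{equation}\label{eq bregman}
\sqrt N\,|\tau-\ell\cdot\rho|=\big|(V(v_+)-\ell\cdot v_+)-(V(v_-)+\ell\cdot v_-)\big|\le V(v)-\ell\cdot v,
\end{equation}
since the two terms in parentheses are nonnegative.

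We now fix a choice of decomposition. Triangulate the unit sphere of $V$ without adding vertices. On each of the resulting simplicial cones we have $v=\sum_{i=1}^N\epsilon_it_ip_i$, with $t_i\ge0$, signs $\epsilon_i$, vertices $p_i$ of $\widehat K$, and $V(v)=N\sum t_i$. We take $v_\pm=\sum_{\epsilon_i=\pm1}t_ip_i$. Then $\rho(v)$ is continuous, and it is tangent to the walls between the cones. The gradient $e=\nabla V$ is constant on each cone, and $e\cdot\rho=\tau$ by \eqref{eq bregman}. Define
\[
\cG=\{a-v_+\in\cC\},\qquad m=\PP(\cG)=\int r .
\]
On $\cG$ we put $X=2(a-v_+)$ and $\xi=X/\sqrt N$. On this event $(v,X)$ has density $r(v)\mu(X)$, and $u=\rho+\xi$.

\subsection{Gaussian noise}

For $\sigma>0$ let $\mu_\sigma,q_\sigma,r_\sigma$ be the convolutions of $\mu,q,r$ with the law of $\sqrt\sigma G$. No noise is added to the last coordinate. The functions $r_\sigma\le q_\sigma$ are positive and log-concave. They are $C^1$, because no wall is horizontal, $\nabla\mu$ is a finite measure, and $\mu_\sigma$ is bounded and continuous. For $D=z+\sqrt\sigma G$ and $\omega\in\R$ set
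\[
P_\sigma(D)=\PP(\cG\mid D)=\frac{\int r_\sigma(D,t)\,dt}{\int q_\sigma(D,t)\,dt},\qquad
M_{\sigma,\omega}(D)=\E[e^{i\omega\tau}\mid D].
\]
The Brascamp--Lieb inequality \cite{BL} gives $\Cov(z\mid D)\le\sigma I$. Since $\nabla\E[\phi\mid D]=\Cov(\phi,z\mid D)/\sigma$ for bounded $\phi(a,b)$, we get
\begin{equation}\label{eq lip}
|\nabla P_\sigma|+|\nabla M_{\sigma,\omega}|\le C\sigma^{-1/2}.
\end{equation}

\section{The scaling flow}\label{sec flow}

We use a dot for the derivative along the flow $(e^{\theta/\sqrt N}a,\,e^{-\theta/\sqrt N}b)$, with $G$ held fixed. Thus $\dot v=u$ and $\dot u=v/N$. The flow preserves $\cC\times\cC$ and Lebesgue measure, and the logarithmic derivative of $\mu(a)\mu(b)$ is $-\tau$. Hence for bounded Lipschitz functions $\phi$,
\begin{equation}\label{eq stein}
\E\,\dot\phi=\E[\tau\phi].
\end{equation}
The convexity of $V$ makes $e\cdot u$ increase along the flow. This controls the variation of $r$.

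\begin{prop}\label{prop wall}
Let $\Phi=\Phi(v)\ge0$ be a bounded $C^1$ function with bounded gradient. Then
\[
\E\big[\one_\cG\,\Phi\,(e\cdot\xi)_+\big]\le\E\big(\tau\Phi-\dot\Phi\big)_++\E\big[\one_\cG|\nabla\Phi\cdot\xi|\big]+C\,\E\big[\one_\cG\,\Phi\,(1+|\tau|)\big].
\]
\end{prop}

\begin{proof}
Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a wall $F$, choose a unit normal $\nu$, and let $e_-$ and $e_+$ be the gradients of $V$ behind and in front of $F$. Then $e_+-e_-$ is a nonnegative multiple of $\nu$, so
\[
j_F(u):=(u\cdot\nu)\big(\chi(e_+\cdot u)-\chi(e_-\cdot u)\big)\ge0 .
\]
Carry out the integration by parts in \eqref{eq stein} for $\phi=\Phi\chi(e\cdot u)$, separately on each cone. Inside a cone the derivative of $e\cdot u$ is $V(v)/N\ge0$. Dropping this term, we obtain
\[
\sum_F\int_F\Phi(v)\int j_F(u)f(v,u)\,du\,dv\le\E\big[\chi(e\cdot u)(\tau\Phi-\dot\Phi)\big]\le\E(\tau\Phi-\dot\Phi)_+ .
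\]
By \eqref{eq dom}, the left hand side is at least
$\mathcal W=\sum_F\int_F\Phi\, r\ \E_\xi\, j_F(\rho+\xi)\,dv$.

Next fix $\xi$, and integrate over $\R^N$ the derivative of $\Phi\,\chi(\tau+e\cdot\xi)\,r$ in the direction $\xi$. On a wall we have $\rho\cdot\nu=0$ and $e_\pm\cdot\rho=\tau$, so the jump contributes exactly $\Phi\,r\,j_F(\rho+\xi)$. Averaging over $\xi$ gives
\[
\E\big[\one_\cG\Phi\chi\; e\cdot\xi\big]=\mathcal W+\E\big[\one_\cG(\chi\,\nabla\Phi\cdot\xi+\Phi\chi'\xi_N)\big],
\]
where $\chi$ and $\chi'$ are evaluated at $\tau+e\cdot\xi$. To conclude, use $x_+\le x\chi(\tau+x)+1+|\tau|$.
\end{proof}

\begin{cor}\label{cor crude}
We have $\int r^*\le C$ and $\E[\one_\cG|e|]\le C\sqrt N$.
\end{cor}

\begin{proof}
Take $\Phi=1$. Since $r$ is even and $e$ is odd, we get $\E[\one_\cG|e\cdot\xi|]\le C$. By \eqref{eq xi} and \eqref{eq smallball}, $\E_\xi|e\cdot\xi|$ is at least $|e_N|$ and at least $c|e|/\sqrt N$. Finally, $2\int r^*=\int|e_N|\,r$.
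\end{proof}

\section{Gaussian fibers}\label{sec gauss}

From now on we fix the noise level $s=(\log N)^2/N$. Unless stated otherwise, $D=z+\sqrt sG$, $P=P_s(D)$ and $M_\omega=M_{s,\omega}(D)$. Along the flow, $\tau$ moves with speed close to $2$. We show that, where $P$ is not small, its conditional law given $D$ is translated with speed close to $1$. This will force the law to be Gaussian.

\subsection{Motion of the fibers}

Put $\bar e=-\nabla\log r_s(D,\tau)=\E[e\mid D,\tau,\cG]$. Then $\bar e\le V$ as a linear functional, so
\[
B(v,G):=V(v)-\bar e\cdot v\ge0 .
\]

\begin{lem}\label{lem B}
We have $\E[\one_\cG B]\le N^{1/2-1/60}$.
\end{lem}

\begin{proof}
Integration by parts for $r$ and for $r_s$ gives $\E[\one_\cG V(v)]=Nm=\E[\one_\cG\,\bar e\cdot(D,\tau)]$. Let $\bar e'$ be the component of $\bar e$ in $\R^n$, and let $x=\sqrt s\,|\bar e'|$. Since $\E[G\mid D,\tau,\cG]=\sqrt s\,\bar e'$, we find
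\[
\E[\one_\cG B]=\sqrt s\;\E[\one_\cG\,\bar e\cdot G]=\E[\one_\cG\, x^2].
\]
By Corollary \ref{cor crude}, $\E[\one_\cG x]\le C\log N$. Also $\bar e\cdot G\le V(G)\le2N\|G\|_K$, so
\[
x^2\le2N\sqrt s\;\E\big[\|G\|_K\bigm| D,\tau,\cG\big].
\]
Let $A=Cn^{1/2-1/25}$ with $C$ large, and let $T=\E[(\|G\|_K-A)_+\mid D,\tau,\cG]$. By Theorem \ref{thrm cited} and Gaussian concentration, $\E[\one_\cG T]$ is negligible. Separating the cases $T\le A$ and $T>A$ gives
\[
x^2\le x\,(4N\sqrt s\,A)^{1/2}+4N\sqrt s\,T .
\]
Thus $\E[\one_\cG x^2]\le C(\log N)^{3/2}N^{1/2-1/50}$.
\end{proof}

\begin{prop}\label{prop motion}
Uniformly for $\omega$ in a bounded set,
\[
\E\big[P^2|\dot P|\big]+\E\big[P^2|\dot M_\omega-i\omega M_\omega|\big]=o(1).
\]
\end{prop}

\begin{proof}
We first work on $\cG$. Fix $\Theta\ge1$, and put $v^\pm=v\pm\Theta\rho$ and $B^\pm=B(v^\pm,G)$. The map $v\mapsto v^\pm$ preserves each cone, and multiplies $t_i$ by $1\pm\epsilon_i\Theta/\sqrt N$. If $J$ is its Jacobian, then
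\[
\log\frac{r(v)}{J\,r(v^\pm)}=\pm\frac{\Theta}{\sqrt N}\sum_i\epsilon_i(Nt_i-1)+O(\Theta^2).
\]
On each cone, the $Nt_i$ are independent standard exponential variables for the normalized measure $r\,dv$. So this logarithm is at most $(\log N)^{3/4}$ outside a set of negligible measure. Since $B^\pm\le2V(v^\pm)\le4V(v)$, a change of variables and Lemma \ref{lem B} give
\begin{equation}\label{eq Bpm}
\E[\one_\cG B^\pm]=o(\sqrt N).
\end{equation}

The function $\varphi(\theta)=\log r_s((D,\tau)+\theta\rho)+\theta\tau$ is concave. On passing from $v$ to $v^\pm$, the two nonnegative terms in \eqref{eq bregman} are multiplied by at least $1/2$. Therefore $|\varphi'(\pm\Theta)|\le2B^\pm/\sqrt N$, and by concavity $\varphi(\pm\Theta)\ge\varphi(0)-2\Theta B^\pm/\sqrt N$. Set
\[
L=\log\frac{\sup_tq_s(D,t)}{r_s(D,\tau)}+\frac{2\Theta(B^++B^-)}{\sqrt N}.
\]
Then Lemma \ref{lem planar} applies, with $t_0=\tau$, to both of the functions
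\[
(x,t)\mapsto e^{x\Theta\tau}q_s\big((D,t)+x\Theta\rho\big),\qquad (x,t)\mapsto e^{x\Theta\tau}r_s\big((D,t)+x\Theta\rho\big).
\]
The ratio of their integrals in $t$ is $P_s(D+x\Theta\rho)$. The normalized Fourier transform of the first is $e^{-i\omega x\Theta\rho_N}M_{s,\omega}(D+x\Theta\rho)$. Differentiating at $x=0$, we get
\[
|\nabla P\cdot\rho|+|\nabla M_\omega\cdot\rho-i\omega\rho_NM_\omega|\le4(L+1)/\Theta .
\]
We have $\int r_s\log(q_s/r_s)\le1$, so \eqref{eq slice} and \eqref{eq Bpm} give $\E[\one_\cG L]\le2+o(1)$. Moreover $\rho_N=V(v)/N$, whence $\E[\one_\cG|\rho_N-1|]=o(1)$. On $\cG$ the vector $\xi$ is independent of $D$, so by \eqref{eq xi} and \eqref{eq lip},
\[
\E\big[\one_\cG(|\nabla P\cdot\xi|+|\nabla M_\omega\cdot\xi|)\big]\le C/\sqrt{Ns}=o(1).
\]
Recall that $u=\rho+\xi$ on $\cG$. As $\Theta$ is arbitrary, we conclude that
\[
\E\big[\one_\cG(|\dot P|+|\dot M_\omega-i\omega M_\omega|)\big]=o(1).
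\]

It remains to remove the indicator. Conditionally on $D$, the pair $(a,b)$ is log-concave, the event $\cG$ has probability $P$, and $\dot P$ and $\dot M_\omega-i\omega M_\omega$ are affine functions of $u$. Apply \eqref{eq smallball} to their real and imaginary parts.
\end{proof}

\subsection{Identification of the law}

\begin{prop}\label{prop gauss}
Let $\psi_0:[0,1]\to[0,1]$ be a fixed smooth function vanishing near $0$. For every fixed $\omega$,
\[
\E\Big[\psi_0(P)\big(|M_\omega|^2-e^{-\omega^2}\big)^2\Big]=o(1).
\]
\end{prop}

\begin{proof}
For $j=1,2$ put $F_j(\omega)=\E[\psi_0(P)|M_\omega|^{2j}]$ and
$\phi=\psi_0(P)|M_\omega|^{2j-2}\,\overline{M_\omega}\,e^{i\omega\tau}$. Then $\E\phi=F_j$ and $F_j'=2j\operatorname{Re}(i\,\E[\tau\phi])$. By Proposition \ref{prop motion} and $\E|\dot\tau-2|=o(1)$, we have $\E|\dot\phi-i\omega\phi|=o(1)$. Now \eqref{eq stein} yields
\[
F_j'(\omega)=-2j\omega F_j(\omega)+o(1),
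\]
locally uniformly in $\omega$. Hence $F_j(\omega)=e^{-j\omega^2}\E\psi_0(P)+o(1)$. Expanding the square finishes the proof.
\end{proof}

\begin{lem}\label{lem cramer}
For every $\varepsilon>0$ there are a finite set $\Omega\subset\R$ and $\eta>0$ with the following property. If $p$ is a log-concave probability density whose characteristic function satisfies $\big||\hat p(\omega)|^2-e^{-\omega^2}\big|\le4\eta$ for $\omega\in\Omega$, then $\sup p\le\gamma+\varepsilon$.
\end{lem}

\begin{proof}
Otherwise there are centered log-concave densities $p_j$ with $\sup p_j>\gamma+\varepsilon$ and $|\hat p_j(\omega)|^2\to e^{-\omega^2}$ for all rational $\omega$. The lower bound on $\sup p_j$ bounds their variances. So a subsequence converges weakly to a law with $|\hat p(\omega)|^2=e^{-\omega^2}$. By Cram\'er's decomposition theorem, this law is Gaussian with variance one. Log-concave densities converging weakly to a Gaussian converge uniformly, a contradiction.
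\end{proof}

\section{Removing the noise}\label{sec noise}

In this section we assume that $m\ge1/N$, and we compare the law of $\tau$ given $D$ with its law given $z$.

\subsection{Translations of $\mu_\sigma$}

For $h\in\R^n$ define
\[
\mathcal A_\sigma(h)=\int\sqrt{\mu_\sigma(x+h)\,\mu_\sigma(x-h)}\,dx .
\]
The noise alone keeps $\mathcal A_\sigma(h)$ bounded below for $|h|\le\sqrt\sigma$. The lower bound on $m$ lets us go further by a power of $\sigma$. The last step of the proof adapts Novikoff's bound for the perceptron \cite{Nov} and the sample compression argument of Littlestone and Warmuth \cite{LW}.

\begin{prop}\label{prop shift}
If $0<\sigma\le N^{-1/2}$ and $|h|\le c\sigma^{9/20}$, then $\mathcal A_\sigma(h)\ge e^{-C\log^2N}$.
\end{prop}

\begin{proof}
By Pr\'ekopa's theorem, the superlevel sets of $\mathcal A_\sigma$ are convex. It therefore suffices to find, for each unit vector $w\in\R^n$, one vector $h$ with $w\cdot h\ge c\sigma^{9/20}$ and $\mathcal A_\sigma(h)\ge e^{-C\log^2N}$. For $x_N>0$ put
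\[
\ell_x(h)=\log\mu_\sigma(x)-\tfrac12\log\mu_\sigma(x+h)-\tfrac12\log\mu_\sigma(x-h).
\]
This is an even convex function of $h$ which vanishes at $0$. Since $\mu_\sigma$ is a Gaussian convolution, its Hessian is at most $I/\sigma$. We have $\mathcal A_\sigma(h)=\int e^{-\ell_x(h)}\mu_\sigma(x)\,dx$. Let $R=\sigma^{-1/20}$, let $k\in[R^5,2R^5]$ be a power of two, and let $\zeta=kR\sqrt\sigma\le1/2$.

\emph{Step 1: a common summand.} The event $\cG$ shows that $\mu\otimes\mu\ge m\Law(y_1+X/2,y_2+X/2)$, where $X$ has law $\mu$ and is independent of some random pair $(y_1,y_2)$. Iterating this,
\[
\mu^{\otimes k}\ge m^{k-1}\Law\big((y_i+X/k)_{i\le k}\big),
\]
where $X=(\alpha U,\sqrt N\alpha)$ is independent of $(y_1,\dots,y_k)$.

Let $\phi$ be the sign of $w\cdot U$ minus its median, and let $U^\pm$ have densities $1\pm\zeta\phi$ with respect to the law of $U$. Then $\E\, w\cdot(U^+-U^-)\ge c\zeta$. We can couple these variables so that $\E|U^+-U^-|^2\le C\zeta^2\log N$. Indeed, solve the Neumann problem $-\Delta g=\phi$ in $K$. Theorem \ref{thrm cited} gives $\E|\nabla g|^2\le C\log N$, and the path $1+t\zeta\phi$ is transported by the velocity field $\zeta\nabla g/(1+t\zeta\phi)$.

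Put $X^\pm=(\alpha U^\pm,\sqrt N\alpha)$ and $A_i^\pm=y_i+X^\pm/k+\sqrt\sigma G_i$, with independent Gaussian vectors $G_i$. The laws $\lambda^\pm$ of $(A^\pm_i)_{i\le k}$ are at most $2N^k\mu_\sigma^{\otimes k}$. The vector $h=(A_i^+-A_i^-)/2$ lies in $\R^n$, does not depend on $i$, and satisfies
\begin{equation}\label{eq moments}
\E\,w\cdot h\ge cR\sqrt\sigma,\qquad\E|h|^2\le CR^2\sigma\log N .
\end{equation}

\emph{Step 2: optimal transport.} The measures $\lambda^\pm$ have the same image modulo the subspace $\{(h,\dots,h):h\in\R^n\}$. On each coset, replace our coupling by the optimal coupling of the conditional laws for the quadratic cost. This preserves \eqref{eq moments}. Let $\lambda$ be the law of the midpoints $A_i=(A_i^++A_i^-)/2$. By McCann's displacement convexity \cite{McC}, applied on each coset, the differential entropy of $\lambda$ is at least the average of those of $\lambda^\pm$. Writing $\KL$ for relative entropy with respect to $\mu_\sigma^{\otimes k}$, this says that
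\[
\KL(\lambda)+\E\sum_i\ell_{A_i}(h)\le\tfrac12\big(\KL(\lambda^+)+\KL(\lambda^-)\big)\le2k\log N .
\]
For suitable constants put $R'=CR\log N$, $L_0=C\log^2N$, and
\[
Q=\{h\in\R^n:\ w\cdot h\ge cR\sqrt\sigma,\ |h|\le R'\sqrt\sigma\}.
\]
By \eqref{eq moments}, $h\in Q$ with probability at least $c/\log N$. Let $\mathcal E$ be the set of tuples $(A_i)$ for which some $h^*\in Q$ satisfies $\ell_{A_i}(h^*)\le L_0$ for at least $k/2$ indices. Markov's inequality gives $\lambda(\mathcal E)\ge c/\log N$. Since $\lambda(\mathcal E)\log(1/\mu_\sigma^{\otimes k}(\mathcal E))\le\KL(\lambda)+\log2$, we obtain
\begin{equation}\label{eq Elower}
\mu_\sigma^{\otimes k}(\mathcal E)\ge e^{-Ck\log^2N}.
\end{equation}

\emph{Step 3: compression.} Fix $h_0\in Q$. Take a tuple in $\mathcal E$, with its vector $h^*$ and its set $I$ of at least $k/2$ indices. As long as some $i\in I$ has $\ell_{A_i}(h_j)>L_0+1$, let $h_{j+1}$ be the point of the convex set $Q\cap\{\ell_{A_i}\le L_0\}$ nearest to $h_j$. The functions $\ell_x$ are $R'/\sqrt\sigma$-Lipschitz on $Q$, so
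\[
|h_j-h^*|^2-|h_{j+1}-h^*|^2\ge|h_j-h_{j+1}|^2\ge\sigma/R'^2 .
\]
The process thus stops after at most $J=4R'^4$ steps. Its output is a point of $Q$ determined by an ordered list of at most $J$ of the $A_i$. At this point $\ell_{A_i}\le L_0+1$ for at least $k/2-J$ indices outside the list. Since $R\ge N^{1/40}$, we have $J\log(k+1)\le k/4$. A union bound gives
\[
\mu_\sigma^{\otimes k}(\mathcal E)\le(k+1)^J\,2^k\,p_*^{k/4},\qquad
p_*=\sup_{h\in Q}\mu_\sigma\{x:\ell_x(h)\le L_0+1\}.
\]
Comparing with \eqref{eq Elower}, we get $p_*\ge e^{-C\log^2N}$. As $\sup_Q\mathcal A_\sigma\ge p_*e^{-L_0-1}$, the proof is complete.
\end{proof}

\subsection{Stability of the fibers}

\begin{lem}\label{lem hellinger}
For all $\sigma>0$, $w\in\R^N$ and $h\in\R^n$,
\[
\sqrt{q_\sigma(w+h)\,q_\sigma(w-h)}\ge r_\sigma(w)\,\mathcal A_\sigma(2h).
\]
\end{lem}

\begin{proof}
Write $\nu=\mu_{\sigma/2}$ and $g_w(x)=\nu(x)\nu(x-w)$, so that $q_\sigma(w)=\int g_w$. By the Cauchy--Schwarz inequality and then the log-concavity of $\nu$,
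\[
\sqrt{q_\sigma(w+h)q_\sigma(w-h)}\ge\int\sqrt{\nu(x+h)\nu(x-h)}\;\nu(x-w)\,dx\ge\int\sqrt{g_w(x+h)g_w(x-h)}\,dx .
\]
Add independent noises of variance $\sigma/2$ to $a$ and $b$. The sum and the difference of the noises are independent. So on $\cG$ the resulting pair has the form $(Y_1+\widetilde X/2,\,Y_2+\widetilde X/2)$, where $\widetilde X$ has law $\mu_\sigma$ and is independent of $(Y_1,Y_2)$. It follows that $g_w\ge r_\sigma(w)k_w$ for almost every $w$, where $k_w$ is a mixture of translates of the density of $\widetilde X/2$. By concavity of the geometric mean, $\int\sqrt{k_w(x+h)k_w(x-h)}\,dx\ge\mathcal A_\sigma(2h)$. The inequality extends to all $w$ by continuity.
\end{proof}

We now let the noise decrease continuously, as in Eldan's stochastic localization \cite{Eld}.

\begin{prop}\label{prop stable}
For fixed $\omega$ and $\eta>0$, the event $\cG\cap\big\{|M_\omega-\E[e^{i\omega\tau}\mid z]|>\eta\big\}$ has negligible probability.
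\end{prop}

\begin{proof}
Let $\sigma\le s$, and let $D$ be a point with $P_\sigma(D)\ge e^{-\log^2N}$. Write $\tilde q=q_\sigma(D,\cdot)$ and $\tilde r=r_\sigma(D,\cdot)$. Log-concavity gives $\sqrt{\sup \tilde q}\int\sqrt{\tilde q}\le2\int\tilde q$. Since $\tilde r\le\sqrt{\tilde q\sup\tilde r}$, we deduce that $\sup\tilde r\ge\frac14P_\sigma(D)^2\sup\tilde q$. Let $t_0$ maximize $\tilde r$. By Lemma \ref{lem hellinger} and Proposition \ref{prop shift},
\[
\sqrt{q_\sigma(D+h,t_0)\,q_\sigma(D-h,t_0)}\ge e^{-C\log^2N}\sup\tilde q\qquad\text{for }|h|\le c\sigma^{9/20}.
\]
Apply Lemma \ref{lem planar} to $e^{\kappa x}q_\sigma(D+xh,t)$, with $\kappa$ chosen to make the values at $(\pm1,t_0)$ equal. This gives
\begin{equation}\label{eq gain}
|\nabla M_{\sigma,\omega}(D)|\le C\sigma^{-9/20}\log^2N .
\end{equation}

Now let $(B_t)$ be an independent Brownian motion in $\R^n$, and put $D_t=z+B_t/t$ for $t\ge1/s$. The last observation $D_t$ is a sufficient statistic for the past of this process. Hence $P_{1/t}(D_t)$ and $M_{1/t,\omega}(D_t)$ are continuous martingales, and the second converges to $\E[e^{i\omega\tau}\mid z]$. Let $T$ be the first time at which $P_{1/t}(D_t)\le e^{-\log^2N}$. Then $\PP(\cG\cap\{T<\infty\})\le e^{-\log^2N}$. By \eqref{eq gain}, the quadratic variation of the second martingale up to time $T$ is at most
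\[
C\log^4N\int_{1/s}^\infty t^{9/10}\,\frac{dt}{t^2}\le N^{-1/20}.
\]
By the exponential martingale inequality, the probability that it moves by more than $\eta$ before time $T$ is negligible.
\end{proof}

\section{Volume of the symmetric hull}\label{sec proof}

We now prove \eqref{eq goal}. Fix $\varepsilon,\delta\in(0,1/4)$, and take $\Omega,\eta$ from Lemma \ref{lem cramer}. Choose smooth functions $\psi_0,\psi_1$ with values in $[0,1]$, such that $\psi_0=0$ on $[0,\delta]$, $\psi_0=1$ on $[2\delta,1]$, $\psi_1=1$ on $[-\eta,\eta]$, and $\psi_1=0$ outside $[-2\eta,2\eta]$. Define
\[
\psi(D)=\psi_0(P)\prod_{\omega\in\Omega}\psi_1\big(|M_\omega|^2-e^{-\omega^2}\big),\qquad
W(z)=1-\E_G\,\psi(z+\sqrt sG).
\]
If $m<1/N$ we set $\psi=0$ and $W=1$ instead. In both cases, Propositions \ref{prop motion} and \ref{prop gauss} give
\begin{equation}\label{eq W}
\E|\dot W|\le\E|\dot\psi|=o(1),\qquad\E[\one_\cG W]\le2\delta+o(1).
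\end{equation}
Also $|\nabla W|\le s^{-1/2}$. We estimate $\int(1-W)r^*$ and $\int Wr^*$ separately.

\subsection{The nearly Gaussian fibers}

Let $\bar q$ be the density of $z$, and let $p_z$ be the conditional density of $\tau$ given $z$. Let $\mathcal B$ be the set of pairs $(z,G)$ such that $D$ lies in the support of $\psi$ but $\sup p_z>\gamma+\varepsilon$. By Lemma \ref{lem cramer} and Proposition \ref{prop stable}, $\PP(\cG\cap\mathcal B)$ is negligible. Since $V$ is $\sqrt N$-Lipschitz in $\tau$, we have $r^*(z)\le\sqrt N\int r(z,\tau)\,d\tau$. Therefore
\begin{equation}\label{eq badset}
\int r^*(z)\,\PP_G(\mathcal B)\,dz\quad\text{is negligible.}
\end{equation}
As $r^*\le\bar q\,\sup p_z$, it follows that
\begin{equation}\label{eq regular}
\int(1-W)\,r^*\le(\gamma+\varepsilon)(1-\E W)+o(1).
\end{equation}

\subsection{The remaining fibers}

For an even smooth compactly supported function $\vartheta:\R\to[0,1]$, put
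\[
\beta(t)=\exp\int_0^t\frac x2\,\vartheta(x)\,dx,\qquad\bar\beta=\E\,\beta(\mathcal N),
\]
where $\mathcal N$ is a standard normal variable. As $\vartheta$ increases to $1$, the number $\bar\beta$ increases to $\E e^{\mathcal N^2/4}=\sqrt2$. We fix $\vartheta$, depending only on $\varepsilon$, so that
\begin{equation}\label{eq beta}
\frac1{\bar\beta\sqrt\pi}\le\gamma+\varepsilon .
\end{equation}

Triangulate $\partial H$ without adding vertices. On each resulting cone write $z=\sum_{i=1}^n\epsilon_it_ix_i$, where the $x_i$ are vertices of $K$, the $\epsilon_i$ are signs, $t_i\ge0$ and $\sum t_i=\|z\|_H$. Lifting $x_i$ to $(x_i,\sqrt N)$ gives a point $(z,\tau_*)$ at which $r=r^*(z)$, together with a minimal decomposition of it. Let $\rho_*$ be the corresponding vector $\rho$.

\begin{lem}\label{lem radial}
We have $\bar\beta\int W r^*\le\int W\beta(\tau_*)\,r^*+o(1)$.
\end{lem}

\begin{proof}
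We first claim that $\int|\nabla W\cdot\rho_*|\,r^*=o(1)$. Fix $z$ and $G$. Conditionally on these, the pair formed by $\tau$ and $\dot\psi=\nabla\psi(D)\cdot u$ is log-concave. By Jensen's inequality with \eqref{eq xi}, then \eqref{eq dom} at $(z,\tau_*)$, and then \eqref{eq slice},
\begin{align*}
r^*(z)\,|\nabla\psi(D)\cdot\rho_*|&\le r^*(z)\,\E_\xi|\nabla\psi(D)\cdot(\rho_*+\xi)|\\
&\le\int|\nabla\psi(D)\cdot u|\,f((z,\tau_*),u)\,du\\
&\le C\,\bar q(z)\,(\sup p_z)\;\E\big[|\dot\psi|\bigm|z,G\big].
\end{align*}
Outside $\mathcal B$, either $\nabla\psi(D)=0$ or $\sup p_z\le1$. So the integral of the left hand side over the complement of $\mathcal B$ is at most $C\,\E|\dot\psi|=o(1)$. The integral over $\mathcal B$ is negligible by \eqref{eq badset} and the Cauchy--Schwarz inequality, because $|\nabla\psi|\,|\rho_*|=O(N\|z\|_H)$. This proves the claim.

On a fixed cone, put $Y=N^{-1/2}\sum\epsilon_i(Nt_i-1)$. Then $\tau_*=\kappa+Y$ for a constant $\kappa$. The component of $\rho_*$ in $\R^n$ is the vector field $N^{-1/2}\sum\epsilon_it_i\,\partial/\partial t_i$. It is tangent to the walls, the derivative of $Y$ along it is $\|z\|_H$, and its divergence with respect to $r^*dz$ is $-Y$. Let $g$ solve Stein's equation
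\[
yg(y)-g'(y)=\beta(\kappa+y)-\E\beta(\kappa+\mathcal N).
\]
The solution can be chosen with $|g|+|g'|\le C\sup\beta$; see \cite[Chapter 2]{CGS}. Integration by parts on the cone gives
\[
\int W\big(Yg(Y)-\|z\|_H\,g'(Y)\big)r^*=\int g(Y)\,(\nabla W\cdot\rho_*)\,r^* .
\]
We have $\int\big|\|z\|_H-1\big|\,r^*=o(1)$ by Corollary \ref{cor crude}. Also $\E\beta(\kappa+\mathcal N)\ge\bar\beta$, since $\beta$ is a nondecreasing function of $|t|$. Summing over the cones and using the claim proves the lemma.
\end{proof}

\begin{lem}\label{lem singular}
We have $\int W\beta(\tau_*)\,r^*\le\pi^{-1/2}\,\E W+C_\varepsilon\sqrt\delta+o(1)$, where $C_\varepsilon$ depends only on $\varepsilon$.
\end{lem}

\begin{proof}
On each fiber,
\[
\beta(\tau_*)\,r^*\le\int\big(-\partial_\tau(\beta r)\big)_+d\tau\le\int\big(\beta\,\E_\xi(e\cdot\xi)_++|\beta'|\big)\,r\,d\tau,
\]
where we used $e_N=\E_\xi(e\cdot\xi)$. Multiply by $W$, integrate, and apply Proposition \ref{prop wall} with $\Phi=W(z)\beta(\tau)$. By \eqref{eq W} we have $\E[\one_\cG W(1+|\tau|)]\le C\sqrt\delta+o(1)$ and $\E|\dot\Phi-2W\beta'|=o(1)$. Moreover $\E[\one_\cG|\nabla W\cdot\xi|]\le C/\sqrt{Ns}=o(1)$. Hence
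\[
\int W\beta(\tau_*)\,r^*\le\E[W\,k(\tau)]+C_\varepsilon\sqrt\delta+o(1),\qquad k(t)=\big(t\beta(t)-2\beta'(t)\big)_+ .
\]
The function $t\beta-2\beta'=t\beta(1-\vartheta)$ has the sign of $t$. So, if $\gamma_2$ is the centered Gaussian density of variance $2$,
\[
\int k\,\gamma_2=-2\int_0^\infty(\beta\gamma_2)'=2\gamma_2(0)=\pi^{-1/2}.
\]
Since $k$ is Lipschitz, Stein's equation $tg-2g'=k-\pi^{-1/2}$ has a solution with $g$ and $g'$ bounded \cite[Chapter 2]{CGS}. Apply \eqref{eq stein} to $Wg(\tau)$ and use \eqref{eq W}. This gives $\E[Wk(\tau)]=\pi^{-1/2}\E W+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm main}]
Lemmas \ref{lem radial} and \ref{lem singular}, together with \eqref{eq beta}, give
\[
\int Wr^*\le(\gamma+\varepsilon)\,\E W+C_\varepsilon\sqrt\delta+o(1).
\]
Adding \eqref{eq regular}, we get $\int r^*\le\gamma+\varepsilon+C_\varepsilon\sqrt\delta+o(1)$. Let $n\to\infty$, then $\delta\to0$, and then $\varepsilon\to0$. This proves \eqref{eq goal}.
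\end{proof}

\end{document}
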